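\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cs}{\mathrm C^\ast}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathscr G}
\newcommand{\Han}{\mathcal H}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Example}[Thm]{Example}
\numberwithin{equation}{section}

\title{Homology and K-theory for branch groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
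\keywords{branch group, self-similar group, group homology, groupoid homology, K-theory}
\subjclass[2020]{20E08, 20J05, 22A22, 46L80}

\begin{document}

\begin{abstract}
We give a formula for the rational homology of an arbitrary branch group, in all degrees, in terms of the homology of groupoids of germs. A companion formula gives the complexified K-theory of the $\cs$-algebra of any countable amenable branch group. We deduce that a just infinite branch multispinal group is rationally acyclic, as are its finite index subgroups and the centralizers of its finite subgroups. This determines the K-theory of the group $\cs$-algebras of the Grigorchuk and Gupta--Sidki $p$-groups after inverting $p$. The Hanoi towers group behaves differently: its groupoid of germs is rationally acyclic, but the group has infinite-dimensional rational homology in every degree at least three.
\end{abstract}

\maketitle
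\tableofcontents

\section{Introduction}

Branch groups first appeared as solutions to the general Burnside problem, in the work of Grigorchuk \cite{G80} and of Gupta and Sidki \cite{GS}. Such a group acts on a rooted tree, and at every level it has a finite index subgroup which acts independently on the subtrees below that level. Branch groups were later found to make up one of the three basic classes of just infinite groups \cite{G00}. Their subgroups, growth and representations have been studied in great detail; see \cite{BGS}.

Their homology is less well understood. Grigorchuk showed that the Schur multiplier of the first Grigorchuk group $\Gamma$ is an infinite elementary abelian $2$-group \cite{G99}. Bartholdi and Siegenthaler computed the multiplier of its twisted twin \cite{BS}, and Hartung approximated several other multipliers \cite{Ha}. In higher degrees we know of no published computation for a finitely generated branch group. One obstacle is dimension: Gandini proved that every finitely generated regular branch group has infinite rational cohomological dimension \cite{Ga}.

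The situation is much better for the associated groupoids. Miller and Steinberg \cite{MS} compute the homology of the Nekrashevych groupoid of a self-similar group, and the K-theory of its $\cs$-algebra, from the transfer and the virtual endomorphism. Li's theorem \cite{Li} then gives the rational homology of the R\"over--Nekrashevych group. For $\Gamma$ and its relatives, the computations in \cite{MS} replace the group by a free product of finite groups with the same groupoid. As is pointed out there, little is known about the higher homology of $\Gamma$ itself, or about the K-theory of $\cs(\Gamma)$.

We pass from the groupoids back to the group. Let $G$ be a branch group acting on a tree $T$. For a vertex $u$, let $\G_u$ be the groupoid of germs of the rigid stabilizer of $u$, acting on the boundary of the subtree at $u$. For the root this is the groupoid of germs $\G$ of $G$. A finite set $\Sigma$ of pairwise incomparable vertices is a \emph{reduced antichain} if the parent of each non-root element of $\Sigma$ is an ancestor of another element of $\Sigma$. Write $G_\Sigma$ for the setwise stabilizer of $\Sigma$, and $H_+$ for homology in positive degrees.

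\begin{thmx}\label{A}
Let $G$ be a branch group and let $k$ be a field in which the indices of the rigid level stabilizers are invertible, for instance $k=\Q$. There is an isomorphism of graded vector spaces
\[
H_*(G,k)\cong\bigoplus_{\Sigma}\Bigl(\bigotimes_{u\in\Sigma}H_+(\G_u,k)\Bigr)_{G_\Sigma},
\]
where $\Sigma$ runs over representatives of the $G$-orbits of reduced antichains. Moreover, the natural map $H_q(G,k)\to H_q(\G,k)$ is surjective for all $q>0$.
\end{thmx}

No finite generation, self-similarity or contraction is assumed. The empty antichain contributes $H_0(G,k)$ and the root contributes $H_+(\G,k)$. The remaining terms take the place of the symmetric and exterior powers in Li's formula for topological full groups. There are more of them here because $G$ preserves distances in the tree.

Centralizers of finite order elements fall under the same formula, and this gives access to K-theory.

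\begin{thmx}\label{B}
Let $G$ be a countable amenable branch group. For $g\in G$ of finite order, let $C_g$ be the group of automorphisms of the tree $T/\langle g\rangle$ induced by the centralizer of $g$. Let $\G^g_u$ be the groupoid of germs of the rigid stabilizer of $u$ in $C_g$. Then, as $\Z/2\Z$-graded vector spaces,
\[
K_*(\cs(G))\otimes\C\cong\bigoplus_{(g)}\bigoplus_\Sigma\Bigl(\bigotimes_{u\in\Sigma}H_+(\G^g_u,\C)\Bigr)_{(C_g)_\Sigma}.
\]
Here $(g)$ runs over the conjugacy classes of finite order elements, and $\Sigma$ over the $C_g$-orbits of reduced antichains in $T/\langle g\rangle$.
\end{thmx}

We carry out the computations for the branch groups which are the main examples of \cite{MS}.

\begin{thmx}\label{C}
Let $G$ be a finite index subgroup of a just infinite branch multispinal group.
\begin{enumerate}
\item The group $G$ and the centralizer in $G$ of each finite subgroup are rationally acyclic.
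\item If $G$ is amenable, then $K_1(\cs(G))$ is a torsion group, and $K_0(\cs(G))\otimes\Q$ has a basis indexed by the conjugacy classes of finite order elements.
\item If $G$ has finite index in the Grigorchuk group (with $p=2$) or in a Gupta--Sidki $p$-group, then $K_1(\cs(G))$ is a $p$-primary torsion group and $K_0(\cs(G))\otimes\Z[1/p]$ is a free $\Z[1/p]$-module of countably infinite rank.
\end{enumerate}
\end{thmx}

The R\"over--Nekrashevych group of the Hanoi towers group is rationally acyclic \cite{MS}, and so is its groupoid of germs. The Hanoi towers group itself is very far from being so.

\begin{thmx}\label{D}
Let $\Han$ be the Hanoi towers group on three pegs. Then $H_q(\Han,\Q)=0$ for $q=1,2$, and $H_q(\Han,\Q)$ is infinite-dimensional for every $q\geq3$. Both $K_0(\cs(\Han))$ and $K_1(\cs(\Han))$ have infinite rank.
\end{thmx}

These are not integral computations. The method divides by the indices of the rigid level stabilizers, so it leaves open the $2$-primary torsion in the homology of $\Gamma$ and in the K-theory of $\cs(\Gamma)$. For the same reason it does not reach groups which are only weakly branch, such as the Basilica group.

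Our approach is to transfer a homology class down the tree. At each level the K\"unneth theorem splits it into tensors, which we filter by the number of factors of positive degree. The transfer respects this filtration. On tensors with one such factor it is the map of Miller and Steinberg, and its direct limit is groupoid homology. Tensors with several factors are sorted by the vertices at which the factors part company, and these vertices form the reduced antichains. The filtration is modelled on the classical descriptions of the homology of wreath products \cite{Na} and of configuration spaces \cite{McD}. The passage to K-theory uses L\"uck's Chern character \cite{L1,L2}.

\section{Branch groups and their groupoids}

Throughout, $T$ is a locally finite rooted tree in which every vertex has a child. We write $o$ for the root, $L_n$ for the $n$th level, $T_v$ for the subtree consisting of $v$ and its descendants, and $\partial T$ for the boundary. A vertex counts as its own ancestor. Homology has coefficients in a field $k$ unless others are shown. Tensor factors are permuted according to the Koszul sign rule.

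\subsection{Branchings}

To deal with centralizers we need a definition which asks for neither faithfulness nor transitivity.

\begin{Def}
Let $G$ act on $T$. A \emph{branching} for $G$ over $k$ is a family of subgroups $(R_v)_{v\in T}$ with the following properties.
\begin{enumerate}
\item[(B1)] $R_o=G$, $gR_vg^{-1}=R_{gv}$ for $g\in G$, and $R_w\leq R_v$ for $w\in T_v$.
\item[(B2)] $R_v$ fixes every vertex outside $T_v$, and the $R_v$ with $v\in L_n$ generate their direct product $R_n$.
\item[(B3)] The index $[G:R_n]$ is finite and invertible in $k$ for all $n$.
\end{enumerate}
\end{Def}

If $G\leq\Aut(T)$, the \emph{rigid stabilizer} of $v$ consists of all elements of $G$ fixing every vertex outside $T_v$. The rigid stabilizers always satisfy (B1) and (B2). We call $G$ \emph{$k$-branching} if they satisfy (B3), and then $R_v$ always denotes the rigid stabilizer. A \emph{branch group} is an infinite level-transitive $\Q$-branching group.

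For $v\in L_n$ and $m\geq n$, put $R_{v,m}=\prod_{w\in L_m\cap T_v}R_w$. Then $R_m=\prod_{v\in L_n}R_{v,m}$, so $R_{v,m}=R_v\cap R_m$ is normal in $R_v$, of index dividing $[G:R_m]$. Hence $(R_w)_{w\in T_v}$ is a branching for $R_v$ acting on $T_v$.

\begin{Lemma}\label{l:centralizer}
Let $G\leq\Aut(T)$ be $k$-branching, let $F\leq G$ be finite and let $C=C_G(F)$. For an $F$-orbit $O$ of vertices put $R_O=C\cap\prod_{w\in O}R_w$. Then $(R_O)$ is a branching over $k$ for $C$ acting on $T/F$. For $w\in O$, projection to $R_w$ identifies $R_O$ with the centralizer in $R_w$ of the stabilizer $F_w$.
\end{Lemma}
\begin{proof}
Conditions (B1) and (B2) are inherited from $G$. An element $(r_w)\in R_n$ commutes with $F$ if and only if $r_{fw}=fr_wf^{-1}$ for all $f\in F$ and $w\in L_n$. This proves the last assertion. It also shows that $C\cap R_n$ is the product of the $R_O$ with $O\subseteq L_n$. Since $[C:C\cap R_n]$ divides $[G:R_n]$, we obtain (B3).
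\end{proof}

For $S\subseteq L_n$, let $\red(S)$ be obtained by replacing each $v\in S$ by its first ancestor, counting from the root, which is not an ancestor of another element of $S$.

\begin{Lemma}\label{l:antichain}
The set $\red(S)$ is a reduced antichain with $|S|$ elements. If $\Sigma$ is a reduced antichain contained in the levels up to $n$, then $\red(S)=\Sigma$ if and only if $S$ consists of one vertex of $L_n\cap T_u$ for each $u\in\Sigma$.
\end{Lemma}
\begin{proof}
Let $u,u'$ replace distinct $v,v'\in S$. As $u$ is not an ancestor of $v'$, it is not an ancestor of $u'$. So we get an antichain with $|S|$ elements. If $u\neq o$, its parent is a common ancestor of $v$ and some other $v'\in S$, and is therefore an ancestor of the corresponding $u'$. Thus $\red(S)$ is reduced.

Conversely, choose $v_u\in L_n\cap T_u$ for each $u\in\Sigma$. Then $u$ is not an ancestor of any other $v_{u'}$, whereas its parent, if it has one, is. Hence $v_u$ is replaced by $u$.
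\end{proof}

\subsection{Groupoids of germs}

The \emph{groupoid of germs} $\G$ of $G\leq\Aut(T)$ is the quotient of $G\ltimes\partial T$ in which $(g,\xi)$ and $(h,\xi)$ are identified when $g$ and $h$ agree near $\xi$. It is ample and need not be Hausdorff. We use the homology described in \cite[Section~4]{MS}. The space $C_q(\G)$ of $q$-chains is spanned by the indicator functions of the compact open Hausdorff subsets of the space $\G^q$ of composable $q$-tuples. The boundary is the alternating sum of the pushforwards along the face maps.

\subsection{Loosely faithful covers}

Let $\widetilde G$ act self-similarly on the tree $X^*$ of words over a finite alphabet, with sections $g|_w$, and let $\overline G\leq\Aut(X^*)$ be its faithful quotient. The action on $X^m$ and the sections at $X^m$ define a homomorphism $\psi_m\colon\widetilde G\to\widetilde G\wr\Sym(X^m)$, and the kernels of these homomorphisms increase with $m$. Following \cite{MS}, the action is \emph{loosely faithful} if $\ker(\widetilde G\to\overline G)=\bigcup_m\ker\psi_m$. In this case we say that each subgroup of $\overline G$ is \emph{covered} by $\widetilde G$.

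The next lemma is a form of a standard argument about covers of contracting groups, cf.\ \cite{BGH}.

\begin{Lemma}\label{l:lift}
Suppose that the action of $\widetilde G$ is loosely faithful. Let $\Pi$ be finitely presented and let $\pi\colon\Pi\to\overline G$ be a homomorphism. For all sufficiently large $m$ and all $w\in X^m$, the homomorphism $\Pi_w\to\overline G$, $h\mapsto\pi(h)|_w$, defined on the stabilizer of $w$, lifts to $\widetilde G$.
\end{Lemma}
\begin{proof}
Lift the images of the generators of $\Pi$ to $\widetilde G$. The finitely many relators are sent to $\ker(\widetilde G\to\overline G)$, and hence to $\ker\psi_m$ for all large $m$. We obtain a homomorphism $\Pi\to\widetilde G\wr\Sym(X^m)$. Its $w$-coordinate on $\Pi_w$ is the required lift.
\end{proof}

\section{The examples}

\begin{Example}[Groups of odometers]\label{ex:odometer}
Let $X=\{0,\dots,d-1\}$ with $d\geq2$, and let $t$ be the automorphism of $X^*$ which adds $1$ in base $d$. Fix $Q\leq\Sym(X)$ containing the cycle induced by $t$. Let $W_Q$ consist of the automorphisms all of whose sections act on $X$ through $Q$, and whose sections at some level are all powers of $t$. Every rigid stabilizer is a copy of $W_Q$, and $W_Q$ is a branch group. Its germs are those of the powers of $t$, so its groupoid of germs is $\Z\ltimes\Z_d$, whatever the choice of $Q$.
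\end{Example}

\begin{Example}[Multispinal groups]\label{ex:multispinal}
A multispinal group is the faithful quotient of a certain loosely faithful self-similar action of a free product $A*B$ of two finite groups; see \cite[Section~3.2]{MS}. This is all that we need from the definition.

The Grigorchuk group is a $2$-group covered by $\Z/2\Z*(\Z/2\Z)^2$, and the Gupta--Sidki $p$-group is covered by $\Z/p\Z*\Z/p\Z$. Both are just infinite branch groups \cite{BGS}. So are the GGS groups of odd prime degree with non-constant defining vector \cite{FGU}, and the \v Suni\'c groups on the binary tree other than $D_\infty$ \cite{FG}, among them the Grigorchuk--Erschler group. All of these groups are generated by bounded automata, and hence are amenable \cite{BKN}.
\end{Example}

\begin{Example}[The Hanoi towers group]\label{ex:hanoi}
Let $X=\{0,1,2\}$ and let $\widetilde\Han$ be the free product of three groups of order two, generated by $s_0,s_1,s_2$. The element $s_x$ fixes the letter $x$ with section $s_x$, and swaps the other two letters with trivial sections. This action is loosely faithful \cite{MS}, and its faithful quotient is $\Han$. The group $\Han$ is regular branch over its commutator subgroup $\Han'$; see \cite{GSu} or \cite[Lemma~3]{Sk}. In particular, the sections at $u$ of the elements of $R_u$ form a subgroup of $\Han$ containing $\Han'$. The group $\Han$ is amenable by \cite{BKN}.
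\end{Example}

\section{Tools for computing homology and K-theory}

\subsection{The normalized transfer}

Let $N$ be a normal subgroup of a group $E$, of finite index invertible in $k$. The inclusion induces an isomorphism $H_*(N)^E\to H_*(E)$; see \cite[Chapter~III, Sections~9--10]{Br}. Its inverse $\tau^E_N$ is the transfer divided by $[E:N]$. Thus $\tau^E_N(z)$ is the unique $E$-invariant class which maps to $z$.

\begin{Lemma}\label{l:transfer}
\leavevmode
\begin{enumerate}
\item The maps $\tau^E_N$ commute with isomorphisms of pairs $(E,N)$ and with the K\"unneth isomorphism for direct products.
\item If $N'\leq N$ is also normal in $E$ of invertible index, then $\tau^E_{N'}=\tau^N_{N'}\tau^E_N$.
\item Let $\pi\colon\Pi\to E$ be a homomorphism and put $\Pi_1=\pi^{-1}(N)$. For $z\in H_*(\Pi)$, the class $\tau^E_N(\pi_*z)$ is the average over $E/N$ of the conjugates of $\pi_*\tau^\Pi_{\Pi_1}(z)$.
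\end{enumerate}
\end{Lemma}
\begin{proof}
In each case the class proposed is invariant and has the correct image under the inclusion. In (3), note that $[\Pi:\Pi_1]$ divides $[E:N]$.
\end{proof}

\subsection{The linear part of the transfer}

Fix a branching for $G$ over $k$, and put $A_n=H_*(R_n)$. By the K\"unneth theorem,
\[
A_n=\bigoplus_{S\subseteq L_n}A(S),\qquad A(S)=\bigotimes_{v\in S}H_+(R_v).
\]
Conjugation makes $A_n$ a $G/R_n$-module, and $g$ carries $A(S)$ to $A(gS)$. By Lemma~\ref{l:transfer}, the maps $\tau^{R_n}_{R_m}\colon A_n\to A_m$ form a $G$-equivariant direct system, and $\tau^{R_n}_{R_m}$ is the tensor product over $v\in L_n$ of the maps $\tau_{v,m}=\tau^{R_v}_{R_{v,m}}$. Define the \emph{linear part} of $\tau_{v,m}$ by
\[
\lambda_{v,m}\colon H_+(R_v)\to\bigoplus_{w\in L_m\cap T_v}H_+(R_w),\qquad
\lambda_{v,m}(z)=\bigl((\pr_w)_*\tau_{v,m}(z)\bigr)_w,
\]
where $\pr_w\colon R_{v,m}\to R_w$ is the projection. Let $F^rA_n$ be the sum of the $A(S)$ with $|S|\geq r$.

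\begin{Lemma}\label{l:filtration}
The map $\tau^{R_n}_{R_m}$ sends $F^rA_n$ into $F^rA_m$. The induced map on $\gr^r=F^r/F^{r+1}$ is given on $A(S)$ by $\bigotimes_{v\in S}\lambda_{v,m}$.
\end{Lemma}
\begin{proof}
The map $\tau_{v,m}$ preserves degree and fixes the class of a point. So it sends $H_+(R_v)$ into the sum of the $A(S')$ with $\emptyset\neq S'\subseteq L_m\cap T_v$. The part with $|S'|=1$ is $\lambda_{v,m}$. Now take the tensor product over $v\in L_n$. A term coming from $A(S)$ has at least $|S|$ factors of positive degree, with equality exactly when the linear part is taken at every $v\in S$.
\end{proof}

The case $r=1$ shows that the linear parts form a direct system. We may therefore define graded vector spaces
\[
P(u)=\varinjlim_m\bigoplus_{w\in L_m\cap T_u}H_+(R_w).
\]
An element $g\in G$ induces an isomorphism $P(u)\to P(gu)$.

\begin{Prop}\label{p:germs}
Let $G\leq\Aut(T)$ be $k$-branching, with groupoid of germs $\G$. There is an isomorphism $H_+(\G)\cong P(o)_G$ which is natural for isomorphisms of rooted trees. It identifies the natural map $H_+(G)\to H_+(\G)$ with the canonical map $H_+(R_o)\to P(o)_G$.
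\end{Prop}
\begin{proof}
Let $\mathscr K_n$ be the discrete groupoid with object set $L_n$ whose arrows are the restrictions $T_v\to T_{gv}$ of elements $g\in G$. Let $\gamma=(g_1,\dots,g_q)$ be a composable tuple of arrows, and call the source $v$ of $g_q$ its source. For $w\in T_v$, restricting $\gamma$ to $T_w$ and its successive images gives a tuple $\gamma_w$. For $m\geq n$ we have a chain map
\[
\Phi_{n,m}\colon C_\bullet(\mathscr K_n)\to C_\bullet(\mathscr K_m),\qquad\gamma\mapsto\sum_{w\in L_m\cap T_v}\gamma_w.
\]
For a self-similar group, this is the transfer followed by the virtual endomorphism, as in \cite[Theorem~A]{MS}.

We first show that $C_\bullet(\G)=\varinjlim C_\bullet(\mathscr K_n)$. The germs of $\gamma$ at the points of $\partial T_v$ form a compact open set $B_\gamma\subseteq\G^q$ homeomorphic to $\partial T_v$, and these sets are a basis for the topology. The set $B_\gamma$ is the disjoint union of the $B_{\gamma_w}$ with $w\in L_m\cap T_v$, and the face maps send it homeomorphically to the sets attached to the faces of $\gamma$. Hence $\gamma\mapsto1_{B_\gamma}$ defines a chain map from the direct limit to $C_\bullet(\G)$.

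To see that it is onto, cover a compact open Hausdorff set $U$ by finitely many sets $B_\gamma\subseteq U$. As $U$ is Hausdorff, each intersection of these is a compact open subset of some $B_\gamma$, and so is a finite disjoint union of sets $B_{\gamma_w}$. By inclusion-exclusion, $1_U$ is in the image.

To see that it is injective, suppose that $c=\sum_ic_i\gamma_i\in C_q(\mathscr K_n)$ maps to the zero function. Fix $\xi\in\partial T$. Among the $\gamma_i$ whose source lies on $\xi$, the coefficients of those with a given germ at $\xi$ sum to zero. Tuples with the same germ at $\xi$ have the same restriction to a sufficiently deep vertex $w$ on $\xi$. So for all $m\geq|w|$, the chain $\Phi_{n,m}(c)$ has no term with source in $T_w$. By compactness of $\partial T$, we have $\Phi_{n,m}(c)=0$ for large $m$. It follows that $H_*(\G)=\varinjlim H_*(\mathscr K_n)$.

Next, restriction to $T_v$ embeds $R_v$ as a normal subgroup of the isotropy group of $\mathscr K_n$ at $v$. The quotient is an image of $G_v/R_n$, so it has invertible order. The homology of a discrete groupoid is the sum, over its orbits, of the homology of the isotropy groups. Hence these embeddings $j_v$ induce an isomorphism
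\[
j\colon\Bigl(\bigoplus_{v\in L_n}H_+(R_v)\Bigr)_G\longrightarrow H_+(\mathscr K_n).
\]

Finally, let $z\in H_+(R_v)$ and represent it by a cycle in $R_{v,m}$ of class $\tau_{v,m}(z)$. Since $R_{v,m}$ fixes $L_m$, the formula for $\Phi_{n,m}$ gives
\[
\Phi_{n,m}\bigl((j_v)_*z\bigr)=\sum_w(j_w)_*(\pr_w)_*\tau_{v,m}(z)=j\bigl(\lambda_{v,m}(z)\bigr).
\]
Thus $j$ is an isomorphism of direct systems. Coinvariants commute with direct limits, so $H_+(\G)\cong P(o)_G$. Every step is natural for isomorphisms of trees, and the last assertion is the case $n=0$, where $\mathscr K_0=G$.
\end{proof}

\subsection{The Chern character}

We use the following combination of the theorem of Higson and Kasparov \cite{HK} with L\"uck's Chern characters \cite{L1,L2}. For a finite cyclic group $Z$ with complex representation ring $\mathrm{Rep}(Z)$, let $\theta_Z\in\mathrm{Rep}(Z)\otimes\Z[1/|Z|]$ be the idempotent whose character is the indicator function of the set of generators.

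\begin{Thm}[Higson--Kasparov, L\"uck]\label{t:chern}
Let $G$ be a countable amenable group and let $i\in\{0,1\}$. Then
\begin{equation}\label{eq:complex}
K_i(\cs(G))\otimes\C\cong\bigoplus_{(g)}\ \bigoplus_{q\equiv i\bmod2}H_q(C_G(g),\C),
\end{equation}
where $(g)$ runs over the conjugacy classes of finite order elements. If $\Lambda\subseteq\Q$ is a ring in which the orders of all finite subgroups of $G$ are invertible, then
\begin{equation}\label{eq:lambda}
K_i(\cs(G))\otimes\Lambda\cong\bigoplus_{(Z)}\bigl(K_i(BC_G(Z))\otimes\Lambda\bigr)\otimes_{\Lambda[W_Z]}\theta_Z(\mathrm{Rep}(Z)\otimes\Lambda).
\end{equation}
Here $(Z)$ runs over the conjugacy classes of finite cyclic subgroups, $W_Z=N_G(Z)/C_G(Z)$, and $K_i(B\,\cdot\,)$ is K-homology with compact supports.
\end{Thm}

\section{Main theorems}

We begin with the formula for an abstract branching.

\begin{Thm}\label{t:main}
Let $(R_v)$ be a branching for $G$ over $k$. Then
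\[
H_*(G)\cong\bigoplus_\Sigma\Bigl(\bigotimes_{u\in\Sigma}P(u)\Bigr)_{G_\Sigma},
\]
where $\Sigma$ runs over representatives of the $G$-orbits of reduced antichains. The canonical map $H_q(G)\to P_q(o)_G$ is surjective for $q\geq1$ and bijective for $q=1$.
\end{Thm}
\begin{proof}
Put $A=\varinjlim A_n$. The normalized transfer identifies $H_*(G)$ with $A_n^G$ for every $n$, compatibly with the direct system. So $H_*(G)\cong A^G$. Every element of $A$ is fixed by some $R_n$, and $G/R_n$ is finite of invertible order. On modules with this property, invariants and coinvariants agree and are exact.

By Lemma~\ref{l:filtration}, $A$ has a $G$-invariant filtration $F^rA=\varinjlim F^rA_n$. It is finite in each degree, since $F^{q+1}A$ vanishes in degree $q$. Consequently
\begin{equation}\label{eq:graded}
H_*(G)\cong A_G\cong\bigoplus_{r\geq0}(\gr^rA)_G,\qquad\gr^rA=\varinjlim_n\bigoplus_{S\subseteq L_n,\ |S|=r}A(S).
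\end{equation}
Group the sets $S$ according to $\red(S)$. By Lemma~\ref{l:antichain},
\[
\bigoplus_{S\subseteq L_n,\ |S|=r}A(S)=\bigoplus_\Sigma\ \bigotimes_{u\in\Sigma}\Bigl(\bigoplus_{v\in L_n\cap T_u}H_+(R_v)\Bigr),
\]
where $\Sigma$ runs over all reduced antichains with $r$ elements in the levels up to $n$. By Lemma~\ref{l:filtration}, the transition maps preserve the summand of $\Sigma$, and act on it as the tensor product of the maps which define the $P(u)$. Therefore
\[
\gr^rA\cong\bigoplus_{|\Sigma|=r}\ \bigotimes_{u\in\Sigma}P(u),
\]
with $G$ permuting the summands as it permutes the antichains. Taking coinvariants and using \eqref{eq:graded} gives the formula.

In positive degrees $A=F^1A$, and the canonical map is $(F^1A)_G\to(\gr^1A)_G=P(o)_G$. This is onto. Its kernel is $(F^2A)_G$, which vanishes in degree $1$.
\end{proof}

The next corollary contains Theorem~\ref{A}.

\begin{Cor}\label{c:main}
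The conclusions of Theorem~\ref{A} hold for every $k$-branching group $G\leq\Aut(T)$, whether or not it is level-transitive.
\end{Cor}
\begin{proof}
The group $\prod_{u\in\Sigma}R_u$ is normal in $G_\Sigma$ and acts on $\bigotimes_{u\in\Sigma}P(u)$ one factor at a time. Hence
\[
\Bigl(\bigotimes_{u\in\Sigma}P(u)\Bigr)_{G_\Sigma}=\Bigl(\bigotimes_{u\in\Sigma}P(u)_{R_u}\Bigr)_{G_\Sigma}.
\]
The group $R_u\leq\Aut(T_u)$ is $k$-branching, with rigid stabilizers $R_w$. Proposition~\ref{p:germs} gives $P(u)_{R_u}\cong H_+(\G_u)$, compatibly with the action of $G$. Both assertions now follow from Theorem~\ref{t:main} and Proposition~\ref{p:germs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $F=\langle g\rangle$ and let $N$ be the kernel of $C_G(g)\to C_g$. An element $c\in N$ preserves the $F$-orbit of every vertex. As $F$ is finite, for each $\xi\in\partial T$ a single element of $F$ agrees with $c$ at infinitely many vertices of $\xi$, and so $c\xi\in F\xi$. Thus $N$ preserves every $F$-orbit in $\partial T$, and it embeds in a Cartesian power of $\Sym(|F|)$. Such a power is locally finite. Hence $N$ is rationally acyclic, and $H_*(C_G(g),\C)\cong H_*(C_g,\C)$.

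By Lemma~\ref{l:centralizer}, each rigid level stabilizer of $C_g$ contains the image of a finite index subgroup of $C_G(g)$. So $C_g$ is $\C$-branching. Now apply Corollary~\ref{c:main} to each summand of \eqref{eq:complex}.
\end{proof}

For self-similar groups, a cover controls the degrees in which the spaces $P(u)$ can be non-zero. The following statement includes centralizers; the group itself is the case $F=1$.

\begin{Thm}\label{t:cover}
Let $G\leq\Aut(X^*)$ be $k$-branching and covered by $\widetilde G$, and let $F\leq G$ be finite. Form the spaces $P(O)$ for the branching of $C_G(F)$ in Lemma~\ref{l:centralizer}.
\begin{enumerate}
\item If $q\geq1$ and $H_q(D)=0$ for every subgroup $D\leq\widetilde G$, then $P_q(O)=0$ for all $O$.
\item Suppose that $\widetilde G$ is a free product of finite groups of invertible order, and that $H_1(R_w)=0$ for all $w\in X^*$. Then $H_+(C_G(F))=0$.
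\end{enumerate}
\end{Thm}
\begin{proof}
Let $z\in H_q(R_O)$ with $q\geq1$. We look for an $m$ with $\lambda_{O,m}(z)=0$.

Every group is a directed colimit of finitely presented groups, and homology commutes with such colimits. So $z=\pi_*z_0$ for some finitely presented $\Pi$, homomorphism $\pi\colon\Pi\to R_O$ and class $z_0\in H_q(\Pi)$. Since $R_O$ commutes with $F$, we get a homomorphism $\Pi\times F\to G$. Choose $m$, at least the level of $O$, for which Lemma~\ref{l:lift} applies to this homomorphism. Put $\Pi_1=\pi^{-1}(R_{O,m})$.

For an $F$-orbit $O'\subseteq X^m$ below $O$, consider
\[
\rho=\pr_{O'}\circ\pi\colon\Pi_1\to R_{O'}.
\]
It is enough to show that each such $\rho$ induces zero on $H_q$. Indeed, $\pi_*\tau^\Pi_{\Pi_1}(z_0)$ then has no component in any $H_+(R_{O'})$. The same holds for its $R_O$-conjugates, and $\lambda_{O,m}(z)=0$ by Lemma~\ref{l:transfer}(3).

Fix $w\in O'$. By Lemma~\ref{l:centralizer}, taking sections at $w$ embeds $R_{O'}$ in $\overline G$, and under this embedding $\rho(h)=\pi(h)|_w$. The subgroup $\Pi_1\times F_w$ fixes $w$, so its section homomorphism lifts to $\widetilde G$. Let $D$ and $\widetilde F$ be the images of $\Pi_1$ and $F_w$ under the lift. Then $\rho$ factors through $D$, and $D$ centralizes the finite group $\widetilde F$. Under the hypothesis of (1) we have $H_q(D)=0$, which proves (1).

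Now assume the hypotheses of (2). The group $\widetilde G$ acts on a tree with trivial edge stabilizers and finite vertex stabilizers of invertible order. So all its subgroups have trivial homology in degrees $q\geq2$, and only $q=1$ remains. If $\widetilde F\neq1$, then $\widetilde F$ fixes exactly one vertex of that tree. This vertex is also fixed by $D$, and so $H_1(D)=0$. If $\widetilde F=1$, then $F_w$ acts trivially on $T_w$. In that case $R_{O'}\cong R_w$ by Lemma~\ref{l:centralizer}, and $H_1(R_{O'})=0$. In both cases $\rho$ induces zero on $H_1$. Thus every $P(O)$ vanishes, and Theorem~\ref{t:main} gives $H_+(C_G(F))=0$.
\end{proof}

For groups covered by a free product, the formula therefore involves nothing but the abelianizations of the rigid stabilizers.

\begin{Cor}\label{c:dimone}
Let $G\leq\Aut(X^*)$ be $k$-branching and covered by a free product of finite groups of invertible order. Then $H_q(\G)=0$ for $q\geq2$, $H_1(\G)\cong H_1(G)$, and
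\[
H_q(G)\cong\bigoplus_{|\Sigma|=q}\Bigl(\bigotimes_{u\in\Sigma}H_1(R_u)\Bigr)_{G_\Sigma},
\]
where $\Sigma$ runs over the $G$-orbits of reduced antichains with $q$ elements.
\end{Cor}
\begin{proof}
By Theorem~\ref{t:cover}(1), each $P(u)$ is concentrated in degree $1$. By Theorem~\ref{t:main} for $R_u$, the canonical map $H_1(R_u)\to P_1(u)_{R_u}\cong H_1(\G_u)$ is an isomorphism. Apply Corollary~\ref{c:main}.
\end{proof}

\section{Computations: odometers and multispinal groups}

\subsection{Groups of odometers}

The groups of Example~\ref{ex:odometer} show that the groupoid of germs alone does not determine the answer.

\begin{Prop}
If $Q=\Sym(X)$, then $W_Q$ has the rational homology of a circle. If $d$ is odd and $Q$ is cyclic of order $d$, then $H_q(W_Q,\Q)$ is infinite-dimensional for every $q\geq2$.
\end{Prop}
\begin{proof}
Every $\G_u$ is a copy of $\Z\ltimes\Z_d$, so $H_+(\G_u,\Q)$ is a line in degree $1$. The group $W_Q$ acts trivially on this line by Proposition~\ref{p:germs}. By Theorem~\ref{A}, a basis of $H_q(W_Q,\Q)$ is indexed by the orbits of reduced antichains of size $q$ on which the stabilizer acts by even permutations.

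For $q\geq2$, a deepest vertex of a reduced antichain has a sibling in the antichain. If $Q=\Sym(X)$, these two can be swapped while the other vertices are fixed, so nothing survives. If $Q$ has odd order, every permutation which occurs is even, and there are infinitely many orbits.
\end{proof}

\subsection{Multispinal groups}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $G$ have finite index in the just infinite branch multispinal group $\overline G$. Then $G$ is covered by $A*B$. Its rigid stabilizers are the intersections of $G$ with those of $\overline G$, so $G$ is $\Q$-branching.

A branch group is not virtually abelian \cite{BGS}. So if $N$ is normal of finite index in $\overline G$, then $[N,N]$ is a non-trivial normal subgroup of $\overline G$ and has finite index. Hence every finite index subgroup of $\overline G$ has finite abelianization. Each rigid stabilizer $R_w$ of $G$ is a direct factor of such a subgroup, and so $H_1(R_w,\Q)=0$. Part (1) now follows from Theorem~\ref{t:cover}(2).

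For (2), take $\Lambda=\Q$ in \eqref{eq:lambda}. By (1), each $BC_G(Z)$ has the rational K-homology of a point. Thus $K_1(\cs(G))\otimes\Lambda=0$ and
\begin{equation}\label{eq:K0}
K_0(\cs(G))\otimes\Lambda\cong\bigoplus_{(Z)}\bigl(\theta_Z(\mathrm{Rep}(Z)\otimes\Lambda)\bigr)_{W_Z}.
\end{equation}
The dimension of the summand for $Z$ is the number of $W_Z$-orbits of generators of $Z$. These orbits correspond to the conjugacy classes of finite order elements, which proves (2).

In (3), the groups $G$, $A$ and $B$ are $p$-groups. So the hypotheses of Theorem~\ref{t:cover}(2) hold for every field $k$ of characteristic other than $p$. By the universal coefficient theorem, every $C_G(Z)$ is acyclic over $\Lambda=\Z[1/p]$. The Atiyah--Hirzebruch spectral sequence shows that $BC_G(Z)$ has the K-homology of a point after tensoring with $\Lambda$. Since $G$ is amenable, \eqref{eq:lambda} gives $K_1(\cs(G))\otimes\Lambda=0$, and \eqref{eq:K0} holds over this ring.

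Each $W_Z$ is a finite $p$-group. So each summand in \eqref{eq:K0} is a direct summand of the free module $\mathrm{Rep}(Z)\otimes\Lambda$, and is free. Finally, $G$ is infinite and residually finite, so it has infinitely many conjugacy classes. All of them consist of finite order elements, and the rank is infinite by (2).
\end{proof}

\section{Computations: the Hanoi towers group}

We keep the notation of Example~\ref{ex:hanoi} and take $k=\Q$. Corollary~\ref{c:dimone} applies. As $\Han$ is generated by involutions, $H_1(\Han)=0$, and so the groupoid of germs of $\Han$ is rationally acyclic. For the higher homology of the group we need the spaces $V_u=H_1(R_u)$.

The elements $s_0$, $s_2s_1s_2$ and $s_1s_2s_1$ fix the letter $0$, with sections $s_0$, $s_1$ and $s_2$. By symmetry and induction, the section map from the stabilizer $\Han_u$ to $\Han$ is onto for every $u\in X^*$.

Let $\sgn$ be the character of $\widetilde\Han$ sending each $s_x$ to $-1$. For $i\in X$, define a character $\chi_i$ by $\chi_i(s_i)=1$ and $\chi_i(s_x)=-1$ for $x\neq i$. Note that $\chi_0\chi_1\chi_2=1$.

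\begin{Lemma}\label{l:characters}
Each $\chi_i$ descends to $\Han$ and is trivial on the rigid level stabilizer $\prod_{x\in X}R_x$. If $g$ fixes a word $u$, then $\chi_i(g|_u)=\chi_i(g)$. Moreover, $H^1(\Han,\Q_{\chi_i})\neq0$.
\end{Lemma}
\begin{proof}
Write $\chi=\chi_i$. Put $\varepsilon(i)=1$ and $\varepsilon(x)=-1$ for $x\neq i$. We have
\begin{equation}\label{eq:signs}
\varepsilon(g(x))\,\chi(g|_x)=\chi(g)\,\varepsilon(x)\qquad(g\in\widetilde\Han,\ x\in X).
\end{equation}
This is checked directly for $g=s_0,s_1,s_2$, and it is preserved under products. It follows that $\chi(g|_u)=\chi(g)$ whenever $g$ fixes $u$. By loose faithfulness, $\chi$ descends to $\Han$. An element of $R_x$ fixes the other two letters with trivial sections, so $\chi$ is trivial on $R_x$.

Choose $j\neq i$. Let $\kappa\colon\widetilde\Han\to\Q$ be the cocycle satisfying $\kappa(gh)=\kappa(g)+\chi(g)\kappa(h)$, with $\kappa(s_j)=1$ and with value $0$ on the other two generators. It is not a coboundary, because a coboundary takes equal values on the two generators where $\chi=-1$. By \eqref{eq:signs},
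\[
\kappa'(g)=\sum_{x\in X}\varepsilon(g(x))\,\kappa(g|_x)
\]
is again a cocycle. On generators, $\kappa'(s_x)=\varepsilon(x)\kappa(s_x)=-\kappa(s_x)$, and so $\kappa'=-\kappa$. By induction on $m$, the cocycle $\kappa$ vanishes on $\ker\psi_m$. It therefore descends to $\Han$, where it defines a non-zero class.
\end{proof}

\begin{Lemma}\label{l:basis}
For every non-empty word $u$, the space $V_u$ has a basis $e_{0,u},e_{1,u},e_{2,u}$. These bases can be chosen so that $g\,e_{i,u}=\chi_i(g)\,e_{i,gu}$ for all $g\in\Han$.
\end{Lemma}
\begin{proof}
By Lemma~\ref{l:characters}, $\chi_i$ occurs in the representation of $\Han$ on $\bigoplus_{x\in X}V_x$, which is $H_1$ of the first rigid level stabilizer. The normalized transfer is injective, so $\chi_i$ occurs in $\bigoplus_{u\in X^n}V_u$ for each $n\geq1$. Let the $e_{i,u}$ be the components of a non-zero eigenvector. They satisfy the stated formula, and they are all non-zero by level-transitivity. The $\chi_i$ have distinct restrictions to $\Han_u$, since $\chi_i(g)=\chi_i(g|_u)$ there and the section map is onto. Hence $e_{0,u},e_{1,u},e_{2,u}$ are linearly independent.

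It remains to show that $\dim V_u\leq3$. Identify $R_u$ with its group of sections at $u$, which contains $\Han'$ with finite index. Then $\Han_u$ acts on $V_u$ through the section map, and the resulting representation of $\Han$ is a quotient of $H_1(\widetilde\Han')$. The latter is a sum of characters of $\widetilde\Han/\widetilde\Han'=(\Z/2\Z)^3$, in which $\chi$ has multiplicity $\dim H^1(\widetilde\Han,\Q_\chi)$. This is $0$ for the trivial character. Otherwise it is one less than the number of generators on which $\chi=-1$. So $V_u$ contains each $\chi_i$ at most once, and its only other possible constituent is $\sgn$.

Suppose that $v\in V_u$ transforms by $\sgn$. The element $s_2s_0s_1$ has sign $-1$ and fixes the letter $0$ with trivial section. Choose $g\in\Han_u$ with $g|_u=s_2s_0s_1$. Then $gv=-v$, while $g$ acts trivially on $V_{u0}$. So the image of $v$ under the equivariant embedding $\tau_{u,|u|+1}\colon V_u\to\bigoplus_xV_{ux}$ has no component in $V_{u0}$. By symmetry it has no component in $V_{u1}$ or $V_{u2}$ either, and $v=0$.
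\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
We have seen that $H_1(\Han)=0$, so let $q\geq2$. A reduced antichain $\Sigma$ of size $q$ does not contain the root. By Lemma~\ref{l:basis}, $\bigotimes_{u\in\Sigma}V_u$ has a basis indexed by the labellings $f\colon\Sigma\to X$, and $\Han$ permutes these bases up to sign. An element $g$ stabilizing $(\Sigma,f)$ multiplies the corresponding basis vector by
\[
\omega(g)=(\text{sign of the permutation $g$ induces on }\Sigma)\cdot\prod_{u\in\Sigma}\chi_{f(u)}(g).
\]
By Corollary~\ref{c:dimone}, $\dim H_q(\Han)$ is the number of orbits of pairs $(\Sigma,f)$ for which $\omega$ is trivial on the stabilizer.

Let $q=2$, so that $\Sigma=\{wx,wy\}$ is a pair of siblings. If the two labels agree, take $g\in\Han_w$ whose section at $w$ is the generator swapping $x$ and $y$. Then $\omega(g)=-1$. If the labels differ, the product of their characters is the third character $\chi_l$. This character is neither trivial nor $\sgn$, so it does not factor through $\Han\to\Sym(X)$. Hence some $h\in\Han$ fixes $X$ pointwise and has $\chi_l(h)=-1$. Any $g\in\Han_w$ with $g|_w=h$ has $\omega(g)=-1$. Therefore $H_2(\Han)=0$.

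Let $q\geq3$. For $n\geq0$ consider the reduced antichain
\[
\Sigma_n=\{0^n2^j0\mid0\leq j\leq q-2\}\cup\{0^n2^{q-2}1\}.
\]
Its only two vertices on a common level are the deepest two. Label these $0$ and $1$. If $q$ is odd, label the other $q-2$ vertices $2$. If $q$ is even, label one of them $0$, one of them $1$ and the rest $2$. In either case the product of the characters of the labels is trivial, and the stabilizer of the labelled antichain fixes it pointwise. So $\omega$ is trivial. The $\Sigma_n$ lie in different orbits, and hence $H_q(\Han)$ is infinite-dimensional.

The statement on K-theory follows from the summand $g=1$ of \eqref{eq:complex}.
\end{proof}

\end{document}
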